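\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\hx}{\hat\xi}

\begin{document}

\title{Ultraviolet Limit of Matrix Field Theories\\ with Higher Order Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the ultraviolet cutoff, at weak coupling, in the complex matrix field theories with
propagator $(e_a+e_b)^{-1}$ and an arbitrary stable interaction $\Tr P(\Phi\Phi^*)$ of degree
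$2p\ge 6$. The spectral dimension may take any value from $2$ up to and including the critical value
$2p/(p-1)$, where the theory is just renormalizable. All Schwinger functions converge, and the limit
is not Gaussian. At the critical dimension the coupling needs no renormalization, while the field is
renormalized by a power of the cutoff. The main tools are a Bergman space representation of the
singular values of $\Phi$ and a determinantal inequality for its singular vectors.
\end{abstract}

\noindent MSC: 81T08, 81T75, 60B20\\
\noindent Key words: Constructive field theory, Matrix field theory, Renormalization.

\section{Introduction}

The loop vertex expansion \cite{Riv07} controls quartic matrix integrals uniformly in the size of the
matrix. Rivasseau \cite{Riv18} extended it to the scalar interaction $(\bar\phi\phi)^p$ and proposed
two further goals. The first concerned invariant models of higher order, and was reached for one
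matrix in \cite{KRS1,KRS2}. The second was to construct renormalizable matrix and tensor \emph{field
theories} with interactions of degree larger than four. In such theories the propagator breaks the
unitary invariance and the Feynman amplitudes diverge.

On this second problem the published constructions known to us are all quartic and
superrenormalizable. They include the two-dimensional Grosse--Wulkenhaar model \cite{Wang,SWW} and
the tensor theories of \cite{DR,RVT}. The just renormalizable quartic matrix theory has been studied
to all orders of perturbation theory \cite{GW,DGMR} and solved in the planar sector \cite{GHW}. A
tower of renormalizable matrix theories of higher degree was found, perturbatively, by Ben Geloun
\cite{BG}.

In this paper we solve the problem for complex matrices. The action is
\begin{equation}\label{action}
S(\Phi)=\sum_{a,b=1}^N(e_a+e_b)|\Phi_{ab}|^2+\lambda\Tr P(\Phi\Phi^*-W),\qquad e_a\asymp a^{2/D},
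\end{equation}
where $P$ is any real monic polynomial of degree $p\ge3$. By power counting the theory is
superrenormalizable for $2\le D<D_p:=2p/(p-1)$ and just renormalizable for $D=D_p$. For all these
values of $D$ and small $\lambda>0$, Theorem \ref{main} provides constants $W=W_N$ and $Z_N$ such that
$Z_N^{-1/2}\Phi$ converges, in law and with all its moments, as $N\to\infty$. The construction has the
following features:
\begin{itemize}
\item the single constant $W_N$ generates all the counterterms of the potential, however many graphs
diverge, and $\lambda$ does not depend on the cutoff,
\item the whole sequence converges, not only a subsequence,
\item the entries of the limit field have tails bounded by $\exp(-r^{2p-\epsilon})$, which reflects
the degree of the interaction and excludes a Gaussian limit,
\item for $D<D_p$ one can take $Z_N=1$, whereas for $D=D_p$ the ratio $\log Z_N/\log N$ stays away
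from zero and has the sign $(-1)^p$.
\end{itemize}
Examples are all the stable polynomials in $\bar\phi\star\phi$ of degree at least three on the Moyal
plane with self-dual harmonic term, and the just renormalizable sextic theory on
$\mathbb T^3\times\mathbb T^3$ with Laplacian propagator.

We use no expansion. As in \cite{LSZ}, the Itzykson--Zuber formula \cite{IZ} integrates out the
angular variables. The singular values then form a determinantal process, which for $\lambda=0$ is the
one of \cite{BP}. A Laplace transform turns its convergence into a problem on Bergman spaces. We treat
that problem by a free boundary and H\"ormander's estimate, a combination familiar from normal matrix
models \cite{AHM}. The conformal map which describes the free boundary is an analog of the change of
variables of \cite{GHW}, and our uniqueness argument is modelled on de Branges' ordering theorem
\cite{dB}. The field is then rebuilt from the eigenvalues of minors \cite{Bar}. Tails were used in a
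similar way to exhibit the interaction of $\phi^4_3$ in \cite{HS}.

We do not prove that the renormalized series is asymptotic or Borel summable to our limit. We do not
treat large couplings, Hermitian fields or tensors of rank at least three either.

\section{Determinantal Representation}\label{sec:det}

Fix $p\ge3$, the polynomial $P$, a dimension $D\in[2,D_p]$ and a sequence $1\le e_1\le e_2\le\cdots$
such that $e_aa^{-2/D}$ is bounded above and below. We put
\[
\sigma=(-1)^p,\qquad q=\tfrac D2-1\in\bigl[0,\tfrac1{p-1}\bigr].
\]
If $D=D_p$ we set $\kappa=p-1$. Otherwise we fix $\kappa>p-1$ with $\kappa q\le1$. Positive constants
$c_0,C_0$ depend only on these data. Constants $c,C$ may also depend on $\lambda\in(0,1]$ and on
parameters declared fixed, but never on $N$, which is always assumed large. We write $z=t+iy$, and
$\PP,\E$ refer to the probability measure proportional to $e^{-S(\Phi)}d\Phi$ on complex $N\times N$
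matrices.

Let $x_1<\dots<x_N<W$ be the common eigenvalues of $X=W-\Phi\Phi^*$ and $\tilde X=W-\Phi^*\Phi$. The
singular value decomposition reads
\begin{equation}\label{svd}
\Phi_{ab}=\sum_{j}(W-x_j)^{1/2}\,U_{aj}\overline{\tilde U_{bj}} .
\end{equation}
Given $x$, the unitary matrices $U$ and $\tilde U$ are independent, and each has density proportional
to $\exp\sum_{a,j}e_ax_j|U_{aj}|^2$ for the Haar measure. In particular, given their moduli, the terms
of \eqref{svd} have independent uniform phases.

Let $V(x)=\lambda P(-x)+\mathrm{const}$, and let $\cE_N$ be the kernel of
$\prod_{a\le N}(\partial_x-e_a)$, with real basis $(G_a)$. The two Itzykson--Zuber integrals cancel
the squared Vandermonde Jacobian of \eqref{svd}. Hence $x$ has density proportional to
\begin{equation}\label{law}
\det[G_a(x_j)]^2\prod_j e^{-V(x_j)}\one_{x_j<W}.
\end{equation}
This is the determinantal process whose kernel is the orthogonal projection $\Pi_N$ of $L^2(\R)$ onto
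\[
H_N=\{Ge^{-V/2}\one_{x<W}:G\in\cE_N\}.
\]
We put $M_N=L^2(-\infty,W)\ominus H_N$. For $a\le N$ and $s<W$ we define
\begin{equation}\label{defm}
\chi_s(x)=e^{e_a(x-s)-(V(x)-V(s))/2}\,\one_{x<s},\qquad
m_a(s)=\operatorname{dist}(\chi_s,H_N)^2 .
\end{equation}

For large $x$ the function $\sigma V$ is convex, so $e^{\sigma V}$ is close to a Laplace transform. We
make this precise. In the variable $v=\lambda^{1/p}x$, the function $\sigma\lambda P(-x)/2$ is a
polynomial $u(v)=v^p/2+\cdots$ whose coefficients are bounded uniformly in $\lambda$. Choose a smooth
$\hat\tau$, equal to $v$ for $v\le0$ and to $u'(v)-\frac{p-2}{4v}$ for $v\ge C_0$, such that for
$v\ge0$
\[
c_0(1+v)^{p-2}\le\hat\tau'(v)\le C_0(1+v)^{p-2},\qquad |\hat\tau''(v)|\le C_0(1+v)^{p-3}.
\]
Let $T=\R$ if $\sigma=1$ and $T=[-\frac14,\infty)$ if $\sigma=-1$, and set
\[
\tau(x)=\lambda^{1/p}\hat\tau(\lambda^{1/p}x),\qquad Q(t)=\int_0^t\tau^{-1},\qquad
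e^{\sigma V_0(x)}=\int_Te^{2tx-2Q(t)}dt ,
\]
where $\tau^{-1}$ is the inverse function. Thus $Q$ is convex and $Q''$ is bounded.

By Laplace's method in the variable $v$, for $x\ge0$ the last integral equals
$\sqrt{\pi\tau'(x)}\exp(2\int_0^x\tau)$ times a factor which lies in $[c_0,C_0]$ and tends to $1$. The
term $-\frac{p-2}{4v}$ compensates the square root. For $x\le0$ one has
$V_0(x)-V_0(0)\le v^2+C_0$, while $V$ grows like $|v|^p$. We can therefore fix the constant in $V$ so
that
\begin{equation}\label{VV}
V_0-V\le C_0\ \text{ on }\R,\qquad \lim_{x\to+\infty}(V_0-V)=0 .
\end{equation}
Note also that $e^{-V_0(x)}\le Ce^{|x|/2}$ for $x\le0$. A superscript $0$ will mean that $V$ is
replaced by $V_0$.

By Plancherel's theorem the map
\[
Bg(z)=\int g(x)e^{zx-\sigma V_0(x)/2}dx,\qquad
\|f\|^2=\frac1{2\pi}\int_{T+i\R}|f|^2e^{-2Q(t)}dt\,dy ,
\]
is an isometry from $L^2(\R)$ into a Bergman space. Let $d_N(z)=\prod_{a\le N}(z-\sigma e_a)$, and
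call $f$ \emph{admissible} if $fd_N^{-\sigma}$ is entire. Let $Q_W$ be equal to $Q$ for $t\le\tau(W)$
and affine with slope $W$ beyond. We define a space $\cK_N$ according to the parity of $p$.
\begin{itemize}
\item If $\sigma=-1$ we set $\cK_N=BH_N^0$. Since
$\int_{-\infty}^We^{(z+e)x}dx=e^{(z+e)W}/(z+e)$, this space consists of the polynomials of degree less
than $N$ multiplied by $e^{zW}/d_N(z)$.
\item If $\sigma=1$ we set $\cK_N=BM_N^0$. It consists of the admissible functions $Bg$ with $g$
supported in $(-\infty,W]$. By the Paley--Wiener theorem every entire $f$ of finite norm is of the
form $Bg$. If moreover $\int|f|^2e^{-2Q_W}<\infty$, then $g$ vanishes for $x>W$, because
$\int e^{2tx-2Q_W}dt=\infty$ there.
\end{itemize}

\section{Properties of $\Pi_N$ and $m_a$}\label{sec:prop}

\begin{theorem}\label{thproj}
For $\lambda$ small enough there are constants $W=W_N\asymp\sum_{a\le N}e_a^{-1}$ with the following
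properties.
\begin{enumerate}
\item[(a)] For every $L\ge0$, $\one_{x<L}\Pi_N$ converges in Hilbert--Schmidt norm, and
$\PP(x_1<-L)\le Ce^{-cL^p}$.
\item[(b)] $m_a(s)\le C_0s^{-\kappa}$ for all $a\le N$ and $C\le s\le W-1$.
\item[(c)] If $D=D_p$, then $\E\,\#\{j:x_j\in[s,2s]\}\le Cs^p$ for $1\le s\le cW$.
\end{enumerate}
\end{theorem}

The proof occupies this section and goes through three lemmas. We first choose $W_N$.

Let $\mathcal C$ be the set of even continuous functions $\gamma$ with $\gamma(0)=0$, of class $C^1$
on $(0,\infty)$, and satisfying there
\[
|\gamma'|\le\tfrac1{10},\qquad|\gamma'(y)-\gamma'(y')|\le|\log(y/y')|^{1/2}.
\]
It is convex, and compact for locally uniform convergence. To $\gamma\in\mathcal C$ we associate the
domain $\Omega=\{\sigma(t-\gamma(y))>0\}$ and its conformal map $\zeta$ onto the right half-plane
which sends $0,\sigma,\infty$ to $0,1,\infty$.

In the variable $\log(\sigma z)$, $\Omega$ is a strip with uniformly $C^{1,1/2}$ boundary and width
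between $\pi-\frac15$ and $\pi+\frac15$. By Kellogg's theorem and Ahlfors' distortion theorem
\cite[Ch.~II, V]{GM}, the function $z\zeta'/\zeta$ is uniformly $\frac12$-H\"older in that variable,
and
\begin{equation}\label{conf}
c_0\le|z\zeta'/\zeta|\le C_0,\qquad |\zeta(z)/\zeta(z')|\ge c_0|z/z'|^{3/4}\quad\text{for }|z|\ge|z'| .
\end{equation}
With $\zeta_a=\zeta(\sigma e_a)$ we define
\[
\sR(z)=\sum_{a\le N}\omega_a\frac{\zeta(z)^2}{\zeta(z)^2-\zeta_a^2},\qquad
\omega_a=\frac{2|\zeta'(\sigma e_a)|}{\zeta_a}\asymp\frac1{e_a}.
\]
The $a$-th term has a pole at $\sigma e_a$ with residue $\sigma$. The boundary value
$\varrho(y)=\sR(\gamma(y)+iy)$ is real, and increases with $|y|$ from $0$ to $\sum\omega_a$.

Where $|t|\le|y|$ we have $|\zeta^2-\zeta_a^2|\ge c_0(|\zeta|^2+\zeta_a^2)$. By \eqref{conf}, $|z\sR'|$
is then at most $C_0\sum e_a^{-1}\min(|z|/e_a,e_a/|z|)^{3/2}$. Since
$\#\{e_a\le r\}\le C_0r^{1+q}$, we obtain in this region
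\begin{equation}\label{Rup}
|z\sR'(z)|\le C_0\min(|z|^{3/2},|z|^q,e_N^q),\qquad |\sR(z)|\le C_0(1+|z|)^{1/\kappa}.
\end{equation}
In the same way $|\sR(z)|\le C_0|z|^{3/2}$ for $|z|\le\frac12$, and for $|y|\ge e_1$
\begin{equation}\label{Rlow}
\varrho(y)\ge c_0\sum_{a\le N,\ e_a\le|y|}e_a^{-1}\ge c_0\min(|y|,e_N)^q .
\end{equation}

Consider the map $\gamma\mapsto\tau\circ\varrho$. By \eqref{Rup}, for $y>0$,
\[
0\le(\tau\circ\varrho)'(y)\le C_0\lambda^{2/p}(1+y)^{\frac{p-2}{p-1}}\min(y^{1/2},y^{q-1})
\le C_0\lambda^{2/p}.
\]
The same bound holds for the H\"older constant of this derivative in $\log y$. Indeed the factors
$\gamma'+i$ and $z\zeta'/\zeta$ are H\"older, and applying $y\partial_y$ to the other factors
preserves their bounds. For small $\lambda$ the map therefore sends $\mathcal C$ into itself. It is
continuous by Carath\'eodory's kernel theorem and \eqref{conf}. The Schauder--Tychonoff theorem gives
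a fixed point. We choose one, $\gamma=\gamma_N$, and we define
\begin{equation}\label{defW}
W_N=\sum_{a\le N}\omega_a,\qquad
\psi_N(z)=\begin{cases}\re\int_0^z\sR(z')dz'&z\in\Omega,\\ Q_W(t)&z\notin\Omega .\end{cases}
\end{equation}
Since $D\ge2$, $W_N\to\infty$. The equation $\gamma=\tau\circ\varrho$ says that $\sR=Q'(t)$ on
$\partial\Omega$. Hence $\psi_N$ is $C^1$ across $\partial\Omega$, and
\begin{equation}\label{lap}
\Delta(\psi_N-\sigma\log|d_N|)=Q_W''\,\one_{\C\setminus\Omega}.
\end{equation}
At fixed $N$ we have $\sR-W=O(|z|^{-3/2})$. So $\psi_N-Wt$ is bounded near infinity in $\Omega$, and
near infinity in $\C$ if $\sigma=-1$.

\begin{lemma}\label{lempsi}
We have $\psi_N\le Q_W$ on $T+i\R$. There is a function $\psi$ such that $\psi_N-\psi\to0$ locally
uniformly in $\C$.
\end{lemma}

\begin{proof}
In $\Omega$ the derivative $\partial_y\psi_N=-\im\sR$ has the sign of $\sigma y$. Moving vertically to
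$\partial\Omega$, we get $\psi_N<Q$ at the points of $\Omega$ with $0\le t<\tau(W)$. If $\sigma=1$,
the maximum principle gives $\psi_N\le Q_W$ in the remaining half-plane. If $\sigma=-1$ and
$-\frac14\le t<0$, then $\psi_N(z)\le\psi_N(t)\le C_0|t|^{5/2}$. For small $\lambda$ this is less than
$Q(t)=\lambda^{-2/p}t^2/2$.

Along any subsequence on which $\gamma_N$ converges, $\zeta$, $\sR$ and $\psi_N$ converge too, by
\eqref{conf}. The limit satisfies \eqref{lap} locally, and by the argument just given it is strictly
below $Q$ on $\Omega\cap(T+i\R)$. Let $(\psi,\Omega)$ and $(\psi',\Omega')$ be two such limits. The
logarithmic poles cancel in $h=\psi-\psi'$, and we must show that $h=0$.

The set $\{h>0\}$ lies in $\Omega'$, where $\Delta h\ge0$ by \eqref{lap}. So $h_+=\max(h,0)$ is
subharmonic in $\C$, and so is $h_-$. Both vanish outside a sector of opening $\theta=\pi+\frac15$.
The poles of $\sR$ are integrable, $q\le\frac12$, and $Q'(t)\le C(1+t)^{1/2}$ for $t\geq0$. This gives
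$\int_{|z|<r}|\nabla h|\le Cr^{5/2}$ for $r\ge1$. Poincar\'e's inequality and the submean property of
$|h|$ then give $|h|\le C(1+|z|)^{3/2}$.

If neither $h_+$ nor $h_-$ vanished identically, the Denjoy--Carleman--Ahlfors estimate
\cite[Ch.~8]{Hay} would give
\[
\max_{|z|=r}h_+\cdot\max_{|z|=r}h_-\ge cr^{4\pi/\theta}
\]
for large $r$. This is impossible since $4\pi/\theta>3$. So we may assume $h\ge0$.

Then $\Omega\subset\Omega'$, and $h$ is harmonic in $\Omega$. This domain contains the quadrant
$\sigma t>|y|$, in which a positive harmonic function is at least $c|t|^2$ on the real axis near $0$.
But $h=O(|t|^{5/2})$ there. Hence $h=0$ in $\Omega$. The subharmonic function $h$ is now supported in
two sectors of opening $\frac15$, so it vanishes by the Phragm\'en--Lindel\"of principle.
\end{proof}

We use H\"ormander's theorem \cite{Hor} in the following form. If $\varphi$ is subharmonic in $\C$ and
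$\Delta\varphi\ge k$ with $k>0$ lower semicontinuous, then $\bar\partial u=\omega$ has a solution with
$\int|u|^2e^{-2\varphi}\le2\int|\omega|^2e^{-2\varphi}/k$, provided the right side is finite.

We take $\varphi=\psi_N-\sigma\log|d_N|+cb$. Here $b$ is the bounded function obtained by subtracting
from $\frac12\log(1+|z|^2)$ the logarithmic potential of the uniform probability on the disk
$|z+3\sigma|<1$. This disk lies outside $\Omega$. By \eqref{lap}, for small $c$ we may take
\[
k=c(1+|z|)^{-4}+\tfrac12Q_W''\one_{\C\setminus\overline\Omega}.
\]
Thus for each $\omega$ there is a function $u$ such that
\begin{equation}\label{dbar}
\bar\partial(ud_N^{-\sigma})=\omega d_N^{-\sigma},\qquad
\|u\|^2\le\int|u|^2e^{-2\psi_N}\le C\int\frac{|\omega|^2e^{-2\psi_N}}{k}=:CJ(\omega).
\end{equation}
By the two descriptions of $\cK_N$ in Section \ref{sec:det}, every admissible $f$ with
$\int|f|^2e^{-2\psi_N}<\infty$ belongs to $\cK_N$. Taking $f=F-u$ we get
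\begin{equation}\label{dist}
\operatorname{dist}(F,\cK_N)^2\le CJ(\bar\partial F)\qquad\text{if }Fd_N^{-\sigma}\in C_c^\infty(\C).
\end{equation}

In the other direction, let $f\in\cK_N$. Since $Q''$ is bounded, the submean inequality on disks of
radius $\frac14$ gives $|f|\le C\|f\|e^{Q}$ outside $\Omega$. The function $\log|f|-\psi_N$ is
subharmonic and bounded above in $\Omega$. Therefore
\begin{equation}\label{maxp}
|f|\le C\|f\|e^{\psi_N}\quad\text{in }\Omega .
\end{equation}

\begin{lemma}\label{lemstrong}
The projections $\Pi_N^0$ converge strongly.
\end{lemma}

\begin{proof}
Let $\cK$ be the space of meromorphic functions $f$ on $\C$ with $\|f\|<\infty$ and $|f|e^{-\psi}$
bounded. By \eqref{maxp}, every weak limit point of a bounded sequence $f_N\in\cK_N$ lies in $\cK$. We
show that conversely $\operatorname{dist}(f,\cK_N)\to0$ for $f\in\cK$. These two facts imply that the
projections onto $\cK_N$ converge strongly. The lemma follows, since $W_N\to\infty$.

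Let $\beta$ be a smooth function equal to $(1+\sigma z/2)^{-3}$ outside the disk $|z+2\sigma|<1$. Let
$\vartheta$ be a smooth cutoff with compact support, equal to $1$ near $0$. Put
$F(z)=f(z)\beta(z/r)\vartheta(z/r')$ with $r'\gg r\gg1$. By dominated convergence $\|F-f\|$ is small.
For large $N$ we may apply \eqref{dist}, and $\bar\partial F$ has two parts.

The first is supported in $|z+2\sigma r|\le r$, where $\psi_N=Q$ and $k\ge c/r$. It contributes at
most $C\|f\|^2/r$ to $J$. The second is supported where $|z|\asymp r'$. There $|f|e^{-\psi_N}$ is
bounded, by Lemma \ref{lempsi}, and $k\ge cr'^{-4}$. At fixed $r$ it contributes
$O(r'^{-2}r'^{-6}r'^4r'^2)=O(r'^{-2})$. We let $N$, $r'$ and $r$ tend to infinity in this order.
\end{proof}

For a small $\delta>0$, independent of $\lambda$, let
$\Sigma=\{\frac12\le\sigma t-\delta|y|\le\frac34\}$. This band surrounds the points $\sigma e_a$. We
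take $\lambda$ so small that $\gamma(y)\le\delta|y|/4$, hence $\Sigma\subset\Omega$.

\begin{lemma}\label{lempoint}
If $G\in\cE_N$ and $\int_{-\infty}^W|G|^2e^{-V_0}=1$, then for all $w\in\C$
\[
|G(w)|\le C\sup_{z\in\Sigma}\,(1+|z|)^4\exp\bigl(\re(\sigma zw)-c|z|\varrho(y)\bigr).
\]
\end{lemma}

\begin{proof}
Let $z\in\Sigma$ with $|y|$ large. By \eqref{Rup} and \eqref{Rlow}, if $\delta$ is small,
$|\sR-\varrho(y)|\le\varrho(y)/2$ on the horizontal segment from $\partial\Omega$ to $z$. At its
starting point $0\le\psi_N\le\gamma(y)\varrho(y)$. Integrating along it gives
$\sigma\psi_N(z)\ge\frac38|t|\varrho(y)$. So $\sigma\psi_N\ge c|z|\varrho(y)-C$ on $\Sigma$. It
suffices to prove $|G(w)|\le CA$, where
$A=\sup_\Sigma(1+|z|)^4|e^{\sigma zw}|e^{-\sigma\psi_N}$ may be assumed finite.

If $\sigma=-1$, let $f\in\cK_N$ be the transform of $Ge^{-V_0/2}\one_{x<W}$. Then $G(w)$ is the sum of
the residues of $f(z)e^{-zw}$. We write it as a contour integral along $\Sigma$ and apply
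\eqref{maxp}.

If $\sigma=1$, let $F=\vartheta e^{zw}$, where $\vartheta$ has bounded gradient and goes from $0$ to
$1$ as one crosses $\Sigma$ to the right. Then $J(\bar\partial F)\le CA^2$. Also
$\int|F|^2e^{-2Q_W}\le CA^2$, because on each vertical line $|e^{zw}|e^{-Q_W}$ is maximal, within the
support of $F$, on $\Sigma$. Let $u$ be given by \eqref{dbar} for $\omega=\bar\partial F$. Then
$F-u=Bg$ with $g$ supported in $(-\infty,W]$ and $\|g\|\le CA$. Moreover $Bg-e^{zw}$ is divisible by
$d_N$. This means that $\int gGe^{-V_0/2}=G(w)$ for all $G\in\cE_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thproj}]
(a) Fix $L$. By \eqref{Rlow}, $\varrho(y)$ is as large as we wish when $|y|$ and $N$ are large. Lemma
\ref{lempoint} thus gives
\begin{equation}\label{Gb}
|G(w)|\le C\ \ (w\in\C,\ |w|\le L),\qquad |G(x)|\le Ce^{x/2}\ \ (x\le L).
\end{equation}
So the unit vectors of $H_N^0$ have uniformly small tails at $-\infty$. By \eqref{VV}, multiplication
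by $\mu=e^{(V_0-V)/2}$ is then bounded above and below on $H_N^0$, uniformly in $N$. Since
$H_N=\mu H_N^0$,
\[
\Pi_N=\mu\Pi_N^0\,(\Pi_N^0\mu^2\Pi_N^0+1-\Pi_N^0)^{-1}\,\Pi_N^0\mu
\]
converges strongly, and Lemma \ref{lempoint} and \eqref{Gb} hold with $V$ in place of $V_0$.

The kernel of $\Pi_N$ is $K_N(x,x')e^{-(V(x)+V(x'))/2}$, and by \eqref{Gb} the $K_N$ form a normal
family. They therefore converge locally uniformly. By dominated convergence the Hilbert--Schmidt norm
of $\one_{x<L}\Pi_N$ tends to that of its strong limit, which proves convergence in that norm. Finally
$\PP(x_1<-L)\le\int_{-\infty}^{-L}K_N(x,x)e^{-V}\le C\int_{-\infty}^{-L}e^{-V}$, where $C$ does not
depend on $L\geq0$.

(c) For $q=1/(p-1)$, Lemma \ref{lempoint} and \eqref{Rlow} give $|G(w)|\le e^{Cs^p}$ for $|w|\le4s$.
By Schwarz's lemma, a normalized $G$ which vanishes to order $n$ at $0$ satisfies
$|G|e^{-V/2}\le2^{-n}e^{Cs^p}$ on $[s,2s]$. This is at most $1$ for a suitable $n\le Cs^p$. Such $G$
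form a subspace of codimension at most $n$, so $\Tr\one_{[s,2s]}\Pi_N\le n+s$.

(b) By \eqref{VV}, $m_a(s)\le C_0m_a^0(s)$ for $s\ge C$. Let $Y=c_0s^\kappa$. By \eqref{Rup} we can
choose $c_0$ so that $|\sR|\le s/4$ wherever $|t|\le|y|\le2Y$. We show that $m_a^0(s)\le1/Y$ for
$s\ge C$.

The function $w(t)=e^{ts-Q(t)-\sigma V_0(s)/2}$ satisfies $\int_Tw^2=1$, and
$(\log w)'=s-\tau^{-1}(t)$. Outside $I=[\tau(s-\frac12),\tau(s+\frac12)]$ we therefore have
$w\le Ce^{-|t-\tau(s)|/8}$, with $|t-\tau(s)|\ge cs^{p-2}\ge cs$.

If $\sigma=-1$, then $f=B\chi_s^0=e^{zs+V_0(s)/2}/(z+e_a)$, so $|f|e^{-Q}=w(t)/|z+e_a|$. Let
$\vartheta$ be a cutoff equal to $1$ on $I\times[-Y,Y]$ and supported in
$[\tau(s-1),\tau(s+1)]\times[-2Y,2Y]$, with $|\partial_t\vartheta|\le C$ and
$|\partial_y\vartheta|\le C/Y$. Inside this rectangle $\psi_N=Q$ and $k\ge cs^{2-p}$. Hence
\[
\|(1-\vartheta)f\|^2\le\frac1{\pi Y}+Ce^{-cs},\qquad
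J(\bar\partial(\vartheta f))\le Cs^{p-2}(Y^{-3}+e^{-cs})=o(Y^{-1}),
\]
and \eqref{dist} applied to $\vartheta f$ gives the claim.

If $\sigma=1$, let $g\in M_N^0$ be a unit vector and $f=Bg$. The function
$x\mapsto\int_{-\infty}^xg(x')e^{e_a(x'-x)-V_0(x')/2}dx'$ vanishes for $x\ge W$, and its Laplace
transform is $f(z)/(e_a-z)$. We invert this transform at $x=s$ along the line $\re z=t$, and average
over $t$ with the weight $w^2$. This yields
\[
|\langle g,\chi^0_s\rangle|\le\frac1{2\pi}\int\frac{w(t)\,|f|e^{-Q}}{|z-e_a|}\,dt\,dy .
\]
By the Cauchy--Schwarz inequality the region $|y|>Y$ contributes at most $(\pi Y)^{-1/2}$.

For $t\in I$ we have $t\le Y$, since $\lambda$ is small and $s$ is large. So for $|y|\le Y$,
$\psi_N(z)\le\psi_N(t+iY)\le ts/4$, whereas $Q(t)\sim\frac{p-1}pts$. We use \eqref{maxp} for $t\in I$,
and $|f|e^{-Q}\le C$ with the bound on $w$ for $t\notin I$. The region $|y|\le Y$ then contributes at
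most $CYe^{-cs}$. Taking the supremum over $g$ completes the proof.
\end{proof}

\section{Interlacing Representation}\label{sec:int}

We now turn to the singular vectors. Fix $k$, and list the indices as $a_1,a_2,\dots$ in an order which
differs from the natural one by a permutation of $\{1,\dots,k\}$. Let $X^{(r)}$ be the minor of $X$
with $a_1,\dots,a_r$ deleted. Its increasing eigenvalues $x^{(r)}_l$ form \emph{level} $r$ of an
interlacing pattern, and $x^{(0)}=x$.

Under the Haar measure the pattern is uniformly distributed \cite{Bar}. Moreover $X_{a_ra_r}$ is the
difference of the sums of levels $r-1$ and $r$. Given $x$, our pattern therefore has density
proportional to
\begin{equation}\label{GT}
\exp\sum_{r\ge1}(e_{a_{r+1}}-e_{a_r})\sum_lx^{(r)}_l ,
\end{equation}
and the pattern of $\tilde X$ is an independent copy. In particular:
\begin{itemize}
\item[(R)] Given the other levels, the points of a level $r\ge1$ are independent. They have densities
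proportional to $e^{\theta x}$, $\theta=e_{a_{r+1}}-e_{a_r}$, on disjoint intervals
$I_l=[\alpha_l,\beta_l]\subset[x_l,x_{l+r}]$. Together, the endpoints of these intervals are the
points of levels $r\pm1$.
\end{itemize}

Set $x^{(r)}_{N-r+1}=W$, let $\xi_r$ be the indicator of $\bigcup_l[x_l^{(r-1)},x_l^{(r)})$, and put
$\hx_r=\xi_r-\frac12\one_{(0,W)}$. By Cramer's rule the Green function
$\cG_r(z)=(X^{(r-1)}-z)^{-1}_{a_ra_r}$ satisfies
\begin{gather}
\cG_r(z)=\frac1{W-z}\prod_{l\le N-r+1}\frac{x_l^{(r)}-z}{x_l^{(r-1)}-z},\label{prod}\\
|z|^{1/2}|W-z|^{1/2}|\cG_r(z)|=\exp\int\hx_r(s)\re\frac1{s-z}\,ds .\label{green}
\end{gather}
We write $\xi^a$ for $\xi_1$ when $a_1=a$. The orders $(1,a,\dots)$ and $(a,1,\dots)$ have the same
levels $0$ and $2$ and opposite values of $\theta$. So (R) gives
\begin{equation}\label{mono}
\E\xi^a(s)\le\E\xi^1(s).
\end{equation}

Expectations over the pattern can be computed as determinants. Let $G_0=e^{ex}$ and let
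$G_1,\dots,G_{n-1}$ be any smooth functions. Dividing the $j$-th column by $e^{ex_j}$ and subtracting
consecutive columns gives
\[
\det[G_a(x_j)]=\int_{x_l<x'_l<x_{l+1}}e^{e(\sum x_j-\sum x'_l)}\det[(\partial-e)G_a(x'_l)]_{a\ge1}\,dx' .
\]
Let $h_0,\dots,h_k$ be smooth and equal to $1$ on $[L,\infty)$, with $L<W$. Define $A_kG=h_kG$ and,
going down, $A_{r-1}G=h_{r-1}\tilde G$, where
\[
(\partial-e_{a_r})\tilde G=A_r(\partial-e_{a_r})G,\qquad \tilde G=G\ \text{ on }[L,\infty).
\]
Applying the previous identity level by level to \eqref{GT}, we obtain for any basis of $\cE_N$
\begin{equation}\label{laplace}
\E\Bigl[\prod_{r\le k}\prod_lh_r(x_l^{(r)})\Bigm|x\Bigr]=\frac{\det[A_0G_a(x_j)]}{\det[G_a(x_j)]}.
\end{equation}

The next lemma reduces the control of the singular vectors to that of $m_a$.

\begin{lemma}\label{lemkey}
Let $\alpha=e_a-V'/2$. On $(-\infty,W)$ we have $1-2\E\xi^a=m_a'+2\alpha m_a$. For every bounded real
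$\varphi$ with compact support in $(-\infty,W)$,
\[
\E\exp\int\varphi\,(\xi^a-\E\xi^a)\le\exp\frac12\int\varphi^2m_a .
\]
\end{lemma}

\begin{proof}
By approximation we may assume $\varphi$ smooth. We use \eqref{laplace} with one deleted index $a$
and $h_1=1/h_0=\exp(-\int_x^W\varphi)$. The product on its left side is then $\exp\int\varphi\xi^a$.
After conjugation by $e^{-V/2}$, the operator $A=A_0$ is characterized by
$(\alpha-\partial)(Ag-g)=\varphi Ag$ and $Ag=g$ near $W$. Thus $A=(1-K)^{-1}$ on $L^2(-\infty,W)$,
where $K$ is the Hilbert--Schmidt Volterra operator with kernel $K(x,s)=\chi_s(x)\varphi(s)$.

Since $\partial_s\chi_s(x)=-\alpha(s)\chi_s(x)$ for $x<s$, one checks on the kernels that
\[
K+K^*=\int(2\alpha\varphi-\varphi')\,\chi_s\otimes\chi_s\,ds,\qquad
KK^*=\int\varphi^2\,\chi_s\otimes\chi_s\,ds .
\]
Both operators are trace class. The kernel of the first is continuous with diagonal $\varphi$, so its
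trace is $\int\varphi$. A Volterra operator has $\det_2(1-K)=1$. The multiplication rule for $\det_2$
\cite[Ch.~9]{Sim} then gives $\det[(1-K)(1-K^*)]=e^{-\int\varphi}$.

We now apply in turn Jensen's inequality, Andr\'eief's formula for \eqref{law}, and Jacobi's formula
for complementary minors:
\begin{align*}
\Bigl(\E e^{\int\varphi\xi^a}\Bigr)^2\le\E\Bigl(\E\bigl[e^{\int\varphi\xi^a}\big|x\bigr]^2\Bigr)
&={\det}_{H_N}(A^*A)\\
&=e^{\int\varphi}\,{\det}_{M_N}\bigl[(1-K)(1-K^*)\bigr].
\end{align*}
The subscripts denote compressions. A positive operator $1+O$ has $\det(1+O)\le e^{\Tr O}$, and the
compression of $\chi_s\otimes\chi_s$ to $M_N$ has trace $m_a(s)$. Hence
\[
2\log\E e^{\int\varphi\xi^a}\le\int\varphi+\int(\varphi'-2\alpha\varphi+\varphi^2)\,m_a .
\]
This holds for all real multiples of $\varphi$, so the terms linear in $\varphi$ on the two sides
coincide. Both claims follow.
\end{proof}

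From now on $\varepsilon>0$ is fixed and small. It is arbitrary if $D<D_p$, and equal to $C_0\lambda$
if $D=D_p$. By Theorem \ref{thproj}(b) we can arrange in both cases that
\[
|\alpha|m_a\le\varepsilon/4\quad\text{on }[Ce_a,W-1].
\]
For $L\ge Ce_a$ we cut $[L,W-1]$ into consecutive \emph{cells} $[s,s+s^{1-p+\varepsilon}]$, and
discard the last incomplete one. A cell $I$ is \emph{bad} if $|\int_I\hx^a|>\varepsilon|I|$. Let $n_L$
be the number of bad cells.

The identity in Lemma \ref{lemkey} gives $|\E\int_I\hx^a|\le\varepsilon|I|/2$. Its inequality, with
$\varphi$ constant on each cell, shows that any given cells are all bad with probability at most
$\prod2e^{-cs^\varepsilon}$. We expand $e^{n_L}=\prod(1+(e-1)\one_{I\text{ bad}})$, and we also apply
the lemma to multiples of $1/s$. With constants independent of $a$, this gives
\begin{gather}
\E e^{n_L}\le1+Ce^{-cL^\varepsilon},\label{cells}\\
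\PP\Bigl(\Bigl|\int_L^\infty(\hx^a-\E\hx^a)\frac{ds}s\Bigr|>r+\frac1L\Bigr)\le2e^{-cr^2L^p}.\label{logtail}
\end{gather}

A cell which is not bad contains a jump of $\xi^a$, that is a point of level $0$ or $1$. Combining
\eqref{cells} with Theorem \ref{thproj}(a), we find an event $\mathcal A_L$, depending only on $x$,
whose probability tends to $1$ uniformly in $N$ as $L\to\infty$, and on which:
\begin{itemize}
\item[(G)] $x_1\ge-L$, and for $r\le k$ an interval $I_l$ containing a point $s\in[2L,W-2]$ has length
at most $C/s$.
\end{itemize}
For the same reason each $x_j$ is tight as $N\to\infty$.

\begin{lemma}\label{lempat}
The points $x_l^{(r)}$ with $r\le k$ of the patterns of $X$ and $\tilde X$ converge jointly in
finite-dimensional distributions. In the limit each level tends to $+\infty$ and the interlacing is
strict.
\end{lemma}

\begin{proof}
In \eqref{laplace} let the functions $h_r-1$ have compact support in $(-L,L)$. By induction and
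integration by parts,
\[
A_0G(x)=G(x)\prod_rh_r(x)+\int_x^La(x,s)G(s)\,ds ,
\]
where $a$ is smooth, compactly supported in $s$ and of at most exponential growth in $x$. So after
conjugation by $e^{-V/2}$, $A_0-1$ is a bounded operator localized in $(-\infty,L)$ and independent of
$N$. The same holds for the operator $\tilde A_0$ attached to the second pattern. By Andr\'eief's
formula the joint Laplace functional is $\det[1+\Pi_N(\tilde A_0^*A_0-1)\Pi_N]$. It converges by
Theorem \ref{thproj}(a).

Each labelled point is tight, and the mean number of points below any fixed $L$ is bounded. Every
limit in law of the labelled points is therefore locally finite, and it is determined by its Laplace
functional.

Consider now an interlacing inequality $x'\le x''$. Lower by $\delta\in[0,1]$ the point $x'$ and all
the points, in both patterns, which interlacing forces to lie below it. Their number does not depend on
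$N$, and all the constraints are preserved. As long as these points lie in a fixed compact set, the
joint density changes by a bounded factor. So the probability of this event together with
$x''-x'\le\eta$ is at most $C\,\PP(\delta\le x''-x'\le\delta+\eta)$. Averaging over $\delta$ bounds it
by $C\eta$.
\end{proof}

\section{Ultraviolet Limit}

With $W_N$ given by \eqref{defW}, we define the wave function renormalization by
\begin{equation}\label{defZ}
\log Z_N=2\,\E\int_1^{\infty}\hx^1(s)\,\frac{ds}s .
\end{equation}

\begin{theorem}\label{main}
Let $P$ be a real monic polynomial of degree $p\ge3$, let $2\le D\le D_p$, and let $(e_a)$ be
nondecreasing with $e_1\ge1$ and $e_a\asymp a^{2/D}$. There is $\lambda_0>0$ such that the following
holds for the action \eqref{action} with $0<\lambda<\lambda_0$ and $W=W_N$.
\begin{enumerate}
\item[(i)] As $N\to\infty$, $Z_N^{-1/2}\Phi$ converges in finite-dimensional distributions, and with
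all its moments, to an infinite random matrix $\phi$.
\item[(ii)] Let $\epsilon>0$ be arbitrary if $D<D_p$, and $\epsilon=C_0\lambda<1$ if $D=D_p$. There
is $C$ such that for all $a,b$, $\phi_{ab}\ne0$ almost surely and
\[
\PP(|\phi_{ab}|>r)\le\exp(-r^{2p-\epsilon})\qquad\text{for }r\ge C(e_a+e_b).
\]
In particular $\phi$ is not Gaussian.
\item[(iii)] If $D<D_p$, then $Z_N$ has a finite nonzero limit, so $\Phi$ itself converges. If
$D=D_p$, then for large $N$
\[
c\log N\le(-1)^p\log Z_N\le C_0\lambda\log N .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the constant $Z_N$.} By Lemma \ref{lemkey} and Theorem \ref{thproj}(b), for
$C\le L\le L'\le W-1$,
\begin{equation}\label{flow}
2\,\E\int_L^{L'}\hx^1\frac{ds}s=\int_L^{L'}V'(s)\,m_1(s)\frac{ds}s+O(L^{-1}),\qquad
V'(s)\sim\sigma p\lambda s^{p-1}.
\end{equation}
In particular, for all $L\ge1$,
\begin{equation}\label{meanlog}
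\Bigl|\E\int_1^L\hx^1\frac{ds}s\Bigr|\le\varepsilon\log L+C .
\end{equation}
If $D<D_p$, then $\kappa>p-1$, and \eqref{flow} tends to $0$ as $L\to\infty$, uniformly in $N$. The
integral over $[1,L]$ converges by Lemma \ref{lempat}. Hence $\log Z_N$ converges.

If $D=D_p$, then $W_N\asymp N^{1/p}$, and \eqref{flow} gives the upper bound in (iii). For the lower
bound let $C\le s\le cW$, and cut $[s,2s]$ into intervals $I$ of length $\eta\asymp s^{1-p}$, with a
small constant. By Theorem \ref{thproj}(c), for at least half of them $\xi^1$ is constant on $I$ with
probability at least $\frac12$. Let $\varphi$ be the tent function of height $1$ on such an interval.
Lemma \ref{lemkey} bounds the variance and the mean of $\int\varphi\hx^1$, and gives
\[
c\eta^2\le\E\Bigl(\int\varphi\hx^1\Bigr)^2\le\int_Im_1+C\eta^{-2}\Bigl(\int_Im_1\Bigr)^2 .
\]
So $\int_Im_1\ge c\eta^2$, and $\int_s^{2s}m_1\ge cs^{2-p}$. By \eqref{flow} each such dyadic interval
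contributes at least $c$ to $\sigma\log Z_N$. This proves (iii).

\medskip\noindent
\emph{Step 2: tails.} Fix $a,b$, and write \eqref{svd} as $Z_N^{-1/2}\Phi_{ab}=\sum_jc_j$. In this
step the constants do not depend on $a,b$. Let $L\ge C(e_a+e_b)$, $L_1=L^{1+\varepsilon}$ and
$0\le n\le L^p$. Let $\xi$ stand either for $\xi^a$ in the pattern of $X$ or for $\xi^b$ in that of
$\tilde X$. Let $\mathcal F(L,n)$ be the event that $x_1\ge-L$ and that, for both choices of $\xi$,
\[
n_L\le n,\qquad\int_L^\infty(\hx-\E\hx)\frac{ds}s\le2 .
\]
By \eqref{cells} and \eqref{logtail}, $\mathcal F(L,L^p)$ fails with probability at most $Ce^{-cL^p}$,
and $\PP(\mathcal F(L,0))\to1$ uniformly in $N$ as $L\to\infty$. We work on $\mathcal F(L,n)$.

Let $\cB$ be the union of $[W-2,W]$ and of all the bad cells. For $s\ge L_1$ put
$\eta=s^{1-p+2\varepsilon}$. Then
\begin{equation}\label{badset}
|\cB\cap[s/2,\infty)|\le Cns^{1-p+\varepsilon}+2\le\varepsilon s/4 ,
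\end{equation}
and for every interval $I\subset[s/2,\infty)$
\begin{equation}\label{dens}
\Bigl|\int_I\hx\Bigr|\le\varepsilon|I|+|\cB\cap I|+\varepsilon\eta .
\end{equation}
Consider the integral of $\hx(s')/s'$. The interval $[L,L_1]$ contributes at most $\varepsilon\log L$
in modulus, and by \eqref{dens} each dyadic interval beyond $L_1$ at most $C_0\varepsilon$. With
\eqref{mono} and \eqref{meanlog} we get
\begin{equation}\label{far}
\int_s^\infty\hx(s')\frac{ds'}{s'}\le\tfrac12\log Z_N+C_0\varepsilon\log s+C .
\end{equation}

For $x\in[s,2s]$ let $d(x)$ be the smallest $d\ge\eta$ such that
$|\cB\cap[x-d',x+d']|\le\varepsilon d'$ for all $d'\in[d,s/2]$. By \eqref{badset}, $d(x)\le s/4$. We
evaluate \eqref{green} at $z=x+id(x)$. By \eqref{dens} and an integration by parts, the points within
distance $s/2$ of $x$ contribute at most $C_0\varepsilon\log s+C$ to the exponent. The others
contribute the left side of \eqref{far}, up to a bounded error.

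On the other hand $\sum_{|x_j-x|\le d}|U_{aj}|^2\le2d\im\cG_1(x+id)$, and $W-x_j\le2|W-z|$ for the
terms of this sum. The same holds for $\tilde U$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{local}
\sum_{|x_j-x|\le d(x)}|c_j|\le C\,d(x)\,s^{-1/2+C_0\varepsilon}.
\end{equation}
The same computation at $z=iL_1$ gives
\begin{equation}\label{head}
\sum_{x_j\le L_1}|c_j|\le CL^{1/2+C_0\varepsilon}.
\end{equation}

Call $x_j\in[s,2s]$ \emph{regular} if $d(x_j)=\eta$, and \emph{singular} otherwise. We cover the points
of each kind by intervals $[x_j-d(x_j),x_j+d(x_j)]$ of the same kind, with overlap at most two. For
regular points these intervals have total length at most $Cs$. For a singular point, by minimality,
$\cB$ fills a fraction $\varepsilon/2$ of the interval. By \eqref{local} and \eqref{badset},
\[
\sum_{\rm regular}|c_j|^2\le Cs^{1-p+C_0\varepsilon},\qquad
\sum_{\rm singular}|c_j|\le C(ns^{1-p}+1)\,s^{-1/2+C_0\varepsilon}.
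\]
We sum over $s=L_1,2L_1,\dots$. The same bounds then hold for all the points beyond $L_1$, with $s$
replaced by $L$.

The phases of the $c_j$ are uniform and independent, also of $X$ and $\tilde X$. We take $n=L^p$,
apply Hoeffding's inequality to the regular terms and add \eqref{head}:
\begin{equation}\label{tail}
\PP\bigl(|Z_N^{-1/2}\Phi_{ab}|>CL^{1/2+C_0\varepsilon}\bigr)\le Ce^{-cL^p}.
\end{equation}
Taking instead $n=0$ shows that
\begin{equation}\label{trunc}
\sum_{x_j>L_1}c_j\longrightarrow0\quad\text{in probability as }L\to\infty,\text{ uniformly in }N .
\end{equation}

\medskip\noindent
\emph{Step 3: Green functions.} Let $g_N=(Z_N/W_N)^{1/2}$. We claim that for $r\le k$ the variables
$|\cG_r(i)|/g_N$ converge in law, jointly with the patterns, to positive limits. By \eqref{green},
\eqref{defZ} and Lemma \ref{lempat}, it suffices to show that
\begin{equation}\label{taillevel}
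\int_L^\infty(\xi_r-\E\xi^1)\frac{ds}s\longrightarrow0
\end{equation}
in probability as $L\to\infty$, uniformly in $N$.

With $f(x)=\log\max(x,2L)$ and the notations of (R),
\[
\int_{2L}^\infty(\xi_r-\xi_{r+1})\frac{ds}s=\sum_l\bigl[2f(x_l^{(r)})-f(\alpha_l)-f(\beta_l)\bigr].
\]
Given the other levels the terms are independent. A term with $\alpha_l\ge2L$ has mean
$O(|I_l|^2/\alpha_l)$ and variance $O(|I_l|^2/\alpha_l^2)$. On $\mathcal A_L$ the term which straddles
$2L$ is $O(1/L)$, and by (G) the sum has conditional mean and variance $O(1/L)$.

So the expressions \eqref{taillevel} for $r=1,\dots,k$ differ by negligible amounts. Their sum does
not depend on the order of the first $k$ indices. For the natural order and $r=1$, \eqref{taillevel}
follows from \eqref{logtail}. This proves the claim for every order.

\medskip\noindent
\emph{Step 4: singular vectors.} We now use the natural order. Let $u_l^{(r)}$ be the unit
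eigenvectors of $X^{(r)}$, with positive first component $u_l^{(r)}(r+1)$. Write the column
$(X_{ar})_{a>r}$ as $\sum_lb_l^{(r)}u_l^{(r)}$. Conjugation by a unitary matrix acting on the indices
$a>r$ and commuting with $X^{(r)}$ preserves the pattern and the law of $X$. So the phases of all the
$b_l^{(r)}$ are uniform, independent, and independent of the patterns. Those with a given $r$ are also
independent of $X^{(r)}$.

Up to signs, $u_j^{(r-1)}(r)^2$ and $|b_l^{(r)}|^2$ are the residues of $\cG_r$ and $1/\cG_r$. We
divide the first and multiply the second by $|\cG_r(i)|$. By interlacing, the factors of \eqref{prod}
located beyond $L$ then contribute $1+O(1/L)$ when the pole stays in a compact set. By Lemma
\ref{lempat} and Step 3, the variables
\begin{equation}\label{diag}
g_N^{-1/2}u_j^{(r-1)}(r),\qquad g_N^{1/2}b_l^{(r)}
\end{equation}
converge jointly, to nonzero limits.

For $r<a\le k$ the eigenvalue equation reads
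\begin{equation}\label{rec}
u_j^{(r-1)}(a)=u_j^{(r-1)}(r)\sum_l\frac{b_l^{(r)}u_l^{(r)}(a)}{x_j^{(r-1)}-x_l^{(r)}} .
\end{equation}
We show that the tail of this series is small in probability, uniformly in $N$. Because of the random
phases, it suffices to do so for $\sum_l\nu_l/(x_l^{(r)})^2$, where $\nu_l=|b_l^{(r)}u_l^{(r)}(a)|^2$.

We apply (R) with the order $(1,\dots,r,a,\dots)$, and write $x'_l$ for $x_l^{(r)}$. By \eqref{prod},
\[
\nu_l=(x'_l-\alpha_l)(\beta_l-x'_l)\prod_{n\ne l}\frac{(\alpha_n-x'_l)(\beta_n-x'_l)}{(x'_n-x'_l)^2}.
\]
For real $s\notin I_n$, an integration by parts in the conditional law of $x_n'$ gives
\[
\E\frac{(\alpha_n-s)(\beta_n-s)}{(x'_n-s)^2}
=1-\theta\,\E\frac{(x'_n-\alpha_n)(\beta_n-x'_n)}{x'_n-s}
\le1+\frac{|\theta|\,|I_n|^2}{|I_n|+\operatorname{dist}(s,I_n)} .
\]
On $\mathcal A_L$ and for $s\ge L^2$, the sum over $n$ of the last fractions is bounded, by (G). Hence
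for $x_l'\ge L^2$ the conditional mean of $\nu_l$ is at most $C|I_l|^2$. The conditional mean of the
corresponding tail of $\sum\nu_l/x_l'^2$ is $O(L^{-2})$, as required.

By downward induction on $r$, \eqref{diag} and \eqref{rec} show that the variables
$g_N^{-1/2}u_j^{(0)}(a)$ with $a\le k$ converge. They do so jointly with their analogs
$g_N^{-1/2}\tilde u_j^{(0)}(b)$ for $\tilde X$. With independent uniform angles $\vartheta_j$, common
to all $a,b$,
\[
c_j=\Bigl(1-\frac{x_j}{W_N}\Bigr)^{1/2}e^{i\vartheta_j}\,g_N^{-1}u_j^{(0)}(a)\,\overline{\tilde u_j^{(0)}(b)} .
\]
So the $c_j$ converge jointly for all $a,b\le k$, and by \eqref{trunc} so do their sums. The bound
\eqref{tail} gives the convergence of all moments, and the tail estimate in (ii) with
$\epsilon=C_0\varepsilon$.

Finally, the argument leading to \eqref{diag} applies to an order which starts with $a$, or with $b$.
It shows that $c_1$ has a nonzero limit. Its phase is uniform and independent of the other terms, so
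$\phi_{ab}\ne0$ almost surely. The law of $\phi_{ab}$ is rotation invariant, not concentrated at $0$,
and decays faster than any Gaussian. It is therefore not Gaussian.
\end{proof}

\section{Appendix: Examples}

\subsection{The $(\bar\phi\phi)^3$ theory}

Let $\phi(x,y)$ be a complex field on $\mathbb T^3\times\mathbb T^3$, viewed as the kernel of an
operator. In the Fourier basis the kinetic operator $-\Delta_x-\Delta_y+2$ has the form \eqref{action},
with $e_n=|n|^2+1$ and $n\in\mathbb Z^3$. Hence $D=3=D_3$. For $P(s)=s^3$ the interaction is, up to a
constant,
\[
\lambda\Tr\bigl[(\Phi\Phi^*)^3-3W_N(\Phi\Phi^*)^2+3W_N^2\,\Phi\Phi^*\bigr],\qquad W_N\asymp N^{1/3}.
\]
The quartic counterterm diverges linearly and the mass counterterm quadratically in the momentum
cutoff. For $\gamma=0$, \eqref{defW} reduces to $W_N=2\sum e_a^{-1}$. Then $3W_N$ is six times the
tadpole, in agreement with the six planar tadpoles of a sextic vertex.

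In this model $Z_N$ tends to zero at a polynomial rate. By Theorem \ref{main}(ii) the moments of the
Fourier coefficients grow at most polynomially, so the limit is a random distribution on
$\mathbb T^6$.

\subsection{The $(\bar\phi\phi)^p$ theory on the Moyal plane}

In the matrix base of the Moyal plane the $\star$-product becomes the matrix product. The kinetic
operator with self-dual harmonic term becomes $e_a+e_b$, with $e_a$ an affine function of $a$
\cite{SWW}. After a rescaling of the field we may assume $e_1\ge1$. Hence $D=2$, which is subcritical
for every $p$. Theorem \ref{main} constructs the theory with interaction
$\lambda\int P(\phi\star\bar\phi-W_N)$, powers being taken for the $\star$-product, for every monic $P$
of degree at least three. Here $W_N\asymp\log N$, and no wave function renormalization is needed.

\begin{thebibliography}{99}

\bibitem{Riv07} V.~Rivasseau, Constructive matrix theory, JHEP \textbf{09} (2007) 008.

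\bibitem{Riv18} V.~Rivasseau, Loop vertex expansion for higher order interactions, Lett. Math. Phys.
\textbf{108} (2018) 1147, arXiv:1702.07602.

\bibitem{KRS1} T.~Krajewski, V.~Rivasseau and V.~Sazonov, Constructive matrix theory for higher order
interaction, Ann. Henri Poincar\'e \textbf{20} (2019) 3997.

\bibitem{KRS2} T.~Krajewski, V.~Rivasseau and V.~Sazonov, Constructive matrix theory for higher order
interaction II: Hermitian and real symmetric cases, Ann. Henri Poincar\'e \textbf{23} (2022) 3431.

\bibitem{Wang} Z.~Wang, Constructive renormalization of the 2-dimensional Grosse--Wulkenhaar model,
Ann. Henri Poincar\'e \textbf{19} (2018) 2435.

\bibitem{SWW} C.~Song, H.~Weber and R.~Wulkenhaar, Stochastic quantization of $\lambda\phi_2^4$-theory
in 2-d Moyal space, arXiv:2502.02355.

\bibitem{DR} T.~Delepouve and V.~Rivasseau, Constructive tensor field theory: the $T^4_3$ model,
Commun. Math. Phys. \textbf{345} (2016) 477.

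\bibitem{RVT} V.~Rivasseau and F.~Vignes-Tourneret, Constructive tensor field theory: the $T^4_4$
model, Commun. Math. Phys. \textbf{366} (2019) 567.

\bibitem{GW} H.~Grosse and R.~Wulkenhaar, Renormalisation of $\phi^4$-theory on noncommutative
$\R^4$ in the matrix base, Commun. Math. Phys. \textbf{256} (2005) 305.

\bibitem{DGMR} M.~Disertori, R.~Gurau, J.~Magnen and V.~Rivasseau, Vanishing of beta function of non
commutative $\Phi^4_4$ theory to all orders, Phys. Lett. B \textbf{649} (2007) 95.

\bibitem{GHW} H.~Grosse, A.~Hock and R.~Wulkenhaar, Solution of the self-dual $\Phi^4$ QFT-model on
four-dimensional Moyal space, JHEP \textbf{01} (2020) 081.

\bibitem{BG} J.~Ben Geloun, Renormalizable models in rank $d\ge2$ tensorial group field theory,
Commun. Math. Phys. \textbf{332} (2014) 117.

\bibitem{LSZ} E.~Langmann, R.~J.~Szabo and K.~Zarembo, Exact solution of quantum field theory on
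noncommutative phase spaces, JHEP \textbf{01} (2004) 017.

\bibitem{IZ} C.~Itzykson and J.-B.~Zuber, The planar approximation II, J. Math. Phys. \textbf{21}
(1980) 411.

\bibitem{BP} A.~Borodin and S.~P\'ech\'e, Airy kernel with two sets of parameters in directed
percolation and random matrix theory, J. Stat. Phys. \textbf{132} (2008) 275.

\bibitem{AHM} Y.~Ameur, H.~Hedenmalm and N.~Makarov, Berezin transform in polynomial Bergman spaces,
Comm. Pure Appl. Math. \textbf{63} (2010) 1533.

\bibitem{dB} L.~de Branges, \emph{Hilbert Spaces of Entire Functions}, Prentice-Hall (1968).

\bibitem{Bar} Yu.~Baryshnikov, GUEs and queues, Probab. Theory Relat. Fields \textbf{119} (2001) 256.

\bibitem{HS} M.~Hairer and R.~Steele, The $\Phi^4_3$ measure has sub-Gaussian tails, J. Stat. Phys.
\textbf{186} (2022) 38.

\bibitem{GM} J.~B.~Garnett and D.~E.~Marshall, \emph{Harmonic Measure}, Cambridge University Press
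(2005).

\bibitem{Hay} W.~K.~Hayman, \emph{Subharmonic Functions}, Vol.~2, Academic Press (1989).

\bibitem{Hor} L.~H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator,
Acta Math. \textbf{113} (1965) 89.

\bibitem{Sim} B.~Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., AMS (2005).

\end{thebibliography}

\end{document}
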